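\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,enumerate,combelow}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{mtheorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\pS}{\pi_{\mathbb{S}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\CC}{\mathcal{C}}

\begin{document}
\title[Optimal regularity for deformations of Lie-Poisson spheres]{Optimal regularity for deformations of the Lie-Poisson sphere of a compact Lie algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Poisson structure which is $C^1$-close to the Lie-Poisson sphere of a compact semisimple Lie algebra is isomorphic to a rescaling of it by a Casimir function, with estimates that lose no derivatives. This was known for $C^p$-close structures, with $p$ growing linearly in the dimension. We extend the normal form to all non-abelian compact Lie algebras, and find the optimal exponent for each of them. The proof uses a heat flow along the symplectic leaves.
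\end{abstract}
\maketitle

\section*{Introduction}

A bivector field $\pi$ on a manifold $M$ is a \textbf{Poisson structure} if the bracket $\{f,g\}=\pi(df,dg)$ obeys the Jacobi identity. We write $X_f=\{f,\cdot\}$ for the \textbf{Hamiltonian} vector field of $f$. The orbits of these vector fields are the \textbf{symplectic leaves}, and the functions with $X_f=0$ are the \textbf{Casimirs}. All objects in this paper are smooth, and manifolds have no boundary. Symbols such as $C^1$ refer to the topology in which the objects are compared.

Let $\g$ be a non-abelian compact Lie algebra with an invariant inner product, and let $G$ be a compact connected Lie group integrating it. Write $\g=\kk\oplus\z$, where $\kk$ is semisimple and $\z$ is the center. The linear Poisson structure $\pi_{\g}$ on $\g^*$ is tangent to the unit sphere $\Sp$, and its restriction $(\Sp,\pS)$ is the \textbf{Lie-Poisson sphere}. Its Casimirs are the $G$-invariant functions; they form a space $\mathfrak{Casim}(\Sp)$.

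For semisimple $\g$, M\u{a}rcu\cb{t} \cite{Ma1} proved that every Poisson structure $C^p$-close to $\pS$ is isomorphic to $f\pS$ for a positive Casimir $f$. The exponent comes from his rigidity theorem \cite{Ma2}, and equals
\[p=7\left(\lfloor \dim(\g)/2\rfloor+5\right).\]
This is $63$ for $\mathfrak{su}(3)$ and $903$ for $\mathfrak{e}_8$; he remarks in \cite{Ma2} that the value is probably not optimal. We know of no later improvement.

Our main result lowers the exponent to $1$ and removes semisimplicity. For a positive function $f$ on $\Sp$, consider the embedding
\[\varphi_f:\Sp\longrightarrow\g^*,\qquad \varphi_f(\xi)=\xi/f(\xi),\qquad S_f:=\varphi_f(\Sp).\]
We call a bivector field $\beta$ on $\Sp$ \textbf{$f$-central} if it is $G$-invariant and $d\varphi_f(\beta)$ takes values in $\Lambda^2\z^*$. If $\dim\z\leq1$, this forces $\beta=0$.

\begin{mtheorem}\label{T1}
Let $\g$ be a non-abelian compact Lie algebra.
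\begin{enumerate}[(a)]
\item For every positive Casimir $f$ there is a $C^1$-open neighborhood $\mathcal{W}_f$ of $f\pS$ such that every Poisson structure $\pi\in\mathcal{W}_f$ satisfies
\[\psi_*\pi=g\pS+\beta,\]
where $\psi$ is a diffeomorphism isotopic to the identity, $g$ is a positive Casimir, and $\beta$ is $g$-central. In particular, $\psi_*\pi=g\pS$ if $\dim\z\leq 1$. For all $k\geq1$,
\[\|\psi-\mathrm{Id}\|_{C^k}+\|g-f\|_{C^k}\leq C_k\|\pi-f\pS\|_{C^k},\]
where $C_k$ depends on $\pi$ only through an upper bound for $\|\pi\|_{C^k}$.
\item Assume that $\g$ is semisimple and that the inner product is $Aut(\g)$-invariant. Fix $1\leq k\leq\infty$, and give Casimirs and Poisson structures the $C^k$-topology. Then $F\mapsto e^F\pS$ induces a homeomorphism from $\mathfrak{Casim}(\Sp)/Out(\g)$ onto an open subset of the moduli space of Poisson structures on $\Sp$ modulo diffeomorphisms.
\end{enumerate}
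\end{mtheorem}

The injectivity in (b) is due to M\u{a}rcu\cb{t}. What is new there is the range of $k$ and the continuity of the inverse.

Next, we determine exactly when Casimirs account for all deformations. Call a topology on bivector fields \textbf{admissible} if $\pS$ has a neighborhood in which every Poisson structure is isomorphic to $f\pS$ for some positive Casimir $f$.

\begin{mtheorem}\label{T2}
Let $\g$ be a non-abelian compact Lie algebra, $0\leq\alpha<1$ and $1\leq q<\infty$.
\begin{enumerate}[(a)]
\item If $\dim\z\leq1$, the $C^1$-topology is admissible. Unless $\g\cong\mathfrak{su}(2)$, the $C^{0,\alpha}$- and $W^{1,q}$-topologies are not.
\item If $\dim\z=2$, the $C^2$-topology is admissible. The $C^{1,\alpha}$- and $W^{2,q}$-topologies are not.
\item If $\dim\z\geq3$, the $C^\infty$-topology is not admissible.
\end{enumerate}
\end{mtheorem}

For $\mathfrak{su}(2)$ the sphere is symplectic, and Moser's argument shows that $C^0$ is admissible. So the optimal exponent is known in all cases.\\

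Both theorems rest on a pinching theorem, which holds on any compact Poisson manifold. For a map $\mu:(M,\pi)\to\g^*$, write $\mu_X=\langle\mu,X\rangle$, and define its \textbf{curvature} $R:M\to\Lambda^2\g^*$ by
\[R(X,Y):=\{\mu_X,\mu_Y\}-\mu_{[X,Y]}.\]
Thus $\mu$ is a Poisson map if and only if $R=0$.

\begin{mtheorem}\label{T3}
There is a constant $\varepsilon>0$, depending only on $\g$ and its inner product, with the following property. Let $(M,\pi)$ be a compact Poisson manifold, and let $\mu:M\to\g^*$ be an immersion such that $|dR|\leq\varepsilon$ in the metric induced by $\mu$. Then there is an immersion $\widetilde\mu:M\to\g^*$ with
\[\{\widetilde\mu_X,\widetilde\mu_Y\}=\widetilde\mu_{[X,Y]}\qquad\text{for all }X\in\kk,\ Y\in\g.\]
For all $k\geq1$ it satisfies $\|\widetilde\mu-\mu\|_{C^k}\leq C_k\|R\|_{C^k}$, where $C_k$ depends only on $\g$, $k$, $\mu$ and an upper bound for $\|R\|_{C^k}$.
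\end{mtheorem}

Several earlier results are close to this one. Conn's linearization theorem \cite{Conn}, the Levi decomposition of Monnier and Zung \cite{MZ}, the rigidity of Hamiltonian actions of Miranda, Monnier and Zung \cite{MMZ}, and the theorem of \cite{Ma2} are proved by Nash-Moser iteration, which needs smallness of many derivatives. Crainic and Fernandes \cite{CF} gave a geometric proof of Conn's theorem. We do not claim the exponent $1$ for the general theorem of \cite{Ma2}.

Our method is modeled on the work of Min-Oo and Ruh \cite{MR1,MR2} in Riemannian geometry. They deform Cartan connections of small curvature into flat ones, using a Bochner formula and, in \cite{MR2}, a heat flow. Our flow is a Yang-Mills type flow for the energy $\int|R|^2$, whose matrix analogue appears in the theory of fuzzy spheres \cite{ARS}. We also use DeTurck's trick \cite{DT} and derivative estimates of Bernstein-Shi type \cite{Shi}. The difficulty specific to Poisson geometry is that the flow smooths only along the leaves of a singular foliation, over which we have no a priori control. The transverse derivatives are handled by commuting them with the flow. The center is handled by letting the diffusion in the central directions decay exponentially in time.\\

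\noindent\textbf{The outline of the paper.} In section 1 we deduce Theorem \ref{T1} from Theorem \ref{T3}. Section 2 contains the algebraic identities behind the flow, and section 3 the proof of Theorem \ref{T3}. In section 4 we prove Theorem \ref{T2}. The last section specializes the results to $\mathfrak{su}(3)$.

\section{Proof of Theorem \ref{T1}}

As in \cite{Ma1}, we view $f\pS$ as a Poisson submanifold of $\g^*$. If $f$ is a positive Casimir and $X,Y\in\g$, the $f\pS$-bracket of the functions $X/f$ and $Y/f$ is $[X,Y]/f$. Hence $\varphi_f:(\Sp,f\pS)\to(\g^*,\pi_\g)$ is a Poisson map.

\begin{proof}[Proof of part (a)]
Put $\mu=\varphi_f$. Its curvature with respect to a Poisson structure $\pi$ is
\[R(X,Y)=(\pi-f\pS)(d\mu_X,d\mu_Y),\]
so $\|R\|_{C^k}\leq C\|\pi-f\pS\|_{C^k}$. If $\pi$ lies in a small $C^1$-ball $\mathcal{W}_f$ around $f\pS$, Theorem \ref{T3} gives a map $\widetilde\mu$ which is $C^1$-close to $\mu$. After shrinking the ball, the maps $\mu_s=(1-s)\mu+s\widetilde\mu$, $s\in[0,1]$, avoid the origin, and the maps $\mu_s/|\mu_s|$ are so $C^1$-close to the identity of $\Sp$ that they form an isotopy. Define
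\[\psi:=\widetilde\mu/|\widetilde\mu|,\qquad g:=1/|\widetilde\mu\circ\psi^{-1}|,\qquad\text{so that}\quad\widetilde\mu=\varphi_g\circ\psi.\]

For $X\in\kk$, the bracket relations say that the Hamiltonian vector field of $\widetilde\mu_X$ is $\widetilde\mu$-related to the infinitesimal coadjoint action of $X$. The center acts trivially on $\g^*$. Therefore $S_g=\widetilde\mu(\Sp)$ is $G$-invariant, which means that $g$ is a Casimir. Since Hamiltonian flows preserve $\pi$, the bivector $\widetilde\mu_*\pi$ is $G$-invariant too. Along $S_g$, the difference $\widetilde\mu_*\pi-\pi_\g$ is the curvature of $\widetilde\mu$, which takes values in $\Lambda^2\z^*$. So $\beta:=\psi_*\pi-g\pS$ is $g$-central.

Given a bound on $\|\pi\|_{C^k}$, the $C^k$-norms of $\psi-\mathrm{Id}$ and of $1/|\widetilde\mu|-f$ are at most a constant times $\|\widetilde\mu-\mu\|_{C^k}$, and $\psi^{-1}$ is bounded in $C^k$. Since $f$ is a fixed smooth function and $g-f=(1/|\widetilde\mu|-f\circ\psi)\circ\psi^{-1}$, the estimate follows from that of Theorem \ref{T3}.
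\end{proof}

\begin{proof}[Proof of part (b)]
By \cite[Theorem 1(b)]{Ma1}, for positive Casimirs $f$ and $g$, the structures $f\pS$ and $g\pS$ are isomorphic if and only if $f$ and $g$ lie in the same $Out(\g)$-orbit. So the induced map is well defined and injective, and it is clearly continuous.

Let $\mathcal{U}$ be a $C^k$-open set of Casimirs. By part (a), the set of Poisson structures isomorphic to some $e^F\pS$ with $F\in\mathcal{U}$ contains a $C^k$-neighborhood of each such $e^F\pS$. Diffeomorphisms act by $C^k$-homeomorphisms, so this set is open. Hence the map is open.
\end{proof}

The first step of the proof of (a) applies to submanifolds of any shape and codimension, because maps $C^1$-close to an embedding are embeddings.

\begin{corollary}
Let $\dim\z\leq1$, and let $M\subset\g^*$ be a compact Poisson submanifold. For every Poisson structure $\pi$ on $M$ sufficiently $C^1$-close to $\pi_{\g|M}$, there is a Poisson embedding $(M,\pi)\to(\g^*,\pi_\g)$ which is $C^1$-close to the inclusion.
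\end{corollary}

\section{Some Lie theoretical identities}

\subsection{The Chevalley-Eilenberg complex}
Fix an orthonormal basis $e_1,\ldots,e_n$ of $\g$ adapted to $\kk\oplus\z$, and call an index $i$ \textbf{central} if $e_i\in\z$. The structure constants, defined by $[e_i,e_j]=\sum c_{ijk}e_k$, are totally skew and vanish if one index is central.

On $\Lambda^\bullet\g^*$, let $\iota_i$ be contraction with $e_i$, and let $\lambda_i$ be its adjoint, exterior multiplication by $e^i$. The coadjoint action and the Chevalley-Eilenberg differential are
\[L_i=-\sum_{j,k}c_{ijk}\lambda_j\iota_k,\qquad d_\g=\tfrac12\sum_i\lambda_iL_i.\]
The $L_i$ are skew and commute with $d_\g$. Cartan's formula, its adjoint, and the equality $d_\g^*=-\frac12\sum L_i\iota_i$ give the anticommutators
\begin{equation}\label{anti}
[d_\g,\iota_i]_+=L_i,\qquad[d_\g^*,\lambda_i]_+=-L_i,\qquad[d_\g,d_\g^*]_+=-\tfrac12\sum_iL_i^2.
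\end{equation}

The operator $\CC:=-\frac14\sum L_i^2$ is non-negative and commutes with all $L_i$. Its kernel on $\Lambda^2\g^*$ consists of the invariant elements. Since $\kk$ is semisimple, this kernel is $\Lambda^2\z^*$. We denote by $2\gamma$ the smallest positive eigenvalue of $\CC$ on $\Lambda^2\g^*$. For $R\in\Lambda^2\g^*$ we write $R=R'+R''$, with $R''\in\Lambda^2\z^*$ and $R'\perp\Lambda^2\z^*$.

\subsection{A Weitzenb\"ock formula}
Let $\mu:(M,\pi)\to\g^*$ be a map with components $\mu_i$, and put $X_i=\{\mu_i,\cdot\}$. Then
\[R_{ij}=\{\mu_i,\mu_j\}-\sum_kc_{ijk}\mu_k,\qquad[X_i,X_j]=\sum_kc_{ijk}X_k+X_{R_{ij}}.\]
Given $\kappa\in(0,1]$, put $\kappa_i=\kappa$ if $i$ is central, and $\kappa_i=1$ otherwise. Let $Z_i=\kappa_iX_i$. On $\Lambda^\bullet\g^*$-valued functions, define
\[D=d_\g+\sum_i\lambda_iX_i,\qquad D^\dagger=d_\g^*-\sum_i\kappa_i^2\iota_iX_i.\]

\begin{lemma}\label{Weitz}
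A variation $\dot\mu$ of $\mu$ induces the variation $D\dot\mu$ of $R$. Moreover, $DR=0$, and
\[DD^\dagger+D^\dagger D=-\sum_i(Z_i+\tfrac12L_i)^2+\CC-\sum_{i,j}\kappa_j^2\lambda_i\iota_jX_{R_{ij}}.\]
\end{lemma}
\begin{proof}
The first claim is the formula $(D\dot\mu)_{ij}=X_i\dot\mu_j-X_j\dot\mu_i-\sum c_{ijk}\dot\mu_k$. Next, $(DR)_{ijk}$ is the cyclic sum of $X_iR_{jk}-\sum_lc_{ijl}R_{lk}$, which vanishes by the Jacobi identities of $\pi$ and $\g$.

Since $L_i=0$ for central $i$, (\ref{anti}) shows that the terms of $[D,D^\dagger]_+$ containing $d_\g$ or $d_\g^*$ add up to $-\frac12\sum L_i^2-2\sum L_iZ_i$. The remaining term is
\[-\sum_iZ_i^2-\sum_{i,j}\kappa_j^2\lambda_i\iota_j[X_i,X_j]=-\sum_iZ_i^2+\sum_kL_kZ_k-\sum_{i,j}\kappa_j^2\lambda_i\iota_jX_{R_{ij}}.\]
Add these and complete the square.
\end{proof}

\subsection{Derivatives along an immersion}
Assume now that $\mu$ is an immersion. Norms are taken in the induced metric $h=\sum d\mu_a\otimes d\mu_a$. Let $\delta_a$ be the gradient of $\mu_a$, viewed as a derivation. For a vector field $Y$ and a function $u$ we have
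\begin{equation}\label{frame}
Y=\sum_a(Y\mu_a)\delta_a,\qquad du=\sum_a(\delta_au)d\mu_a,\qquad X_u=\sum_a(\delta_au)X_a.
\end{equation}
We write $\delta u=(\delta_au)_a$, a $\g^*$-valued function with $|\delta u|=|du|$. The matrix $P_{ab}=\delta_a\mu_b$ is an orthogonal projection, hence bounded.

\begin{lemma}\label{comm}
\begin{enumerate}[(a)]
\item Let $Y$ be a vector field on $M$, or let $Y=\partial_t$ if $\mu$ depends on $t$. If $Y\mu_a=\sum_bs_{ab}\mu_b+v_a$ with $(s_{ab})$ constant and skew, then
\[[Y,\delta_a]=\sum_bs_{ab}\delta_b+\sum_b\Big(\delta_bv_a-\delta_av_b-\sum_cP_{ac}\,\delta_bv_c\Big)\delta_b.\]
\item For functions $u$ and $v$, with $u_a=\delta_au$ and $v_b=\delta_bv$,
\[\delta_c\{u,v\}=\sum_{a,b}\Big(u_av_b\,\delta_c\{\mu_a,\mu_b\}+u_a(X_av_b)P_{cb}-v_b(X_bu_a)P_{ca}\Big).\]
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), skewness gives $\mathcal{L}_Yh=\sum(dv_c\otimes d\mu_c+d\mu_c\otimes dv_c)$. Now take the Lie derivative of $\delta_a=h^{-1}d\mu_a$ and use (\ref{frame}). For (b), expand $d\{u,v\}=\mathcal{L}_{X_u}(\sum v_bd\mu_b)$, substitute $d\{u,\mu_b\}=-\mathcal{L}_{X_b}(\sum u_ad\mu_a)$, and evaluate on $\delta_c$.
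\end{proof}

\section{Proof of Theorem \ref{T3}}

From now on $\kappa=e^{-\gamma t}$. We deform $\mu$ by the flow $\partial_t\mu=-D^\dagger R$, that is,
\begin{equation}\label{flow}
\partial_t\mu_j=\sum_i\kappa_i^2\{\mu_i,R_{ij}\}+\tfrac12\sum_{a,b}c_{abj}R_{ab}.
\end{equation}
The Poisson structure stays fixed. For semisimple $\g$ all $\kappa_i$ equal $1$.

\subsection{Short time existence}

\begin{lemma}\label{short}
For every $t_0\geq0$ and every immersion $x:M\to\g^*$, equation (\ref{flow}) has a smooth solution on some $M\times[t_0,t_1]$, $t_1>t_0$, which starts at $x$ and consists of immersions.
\end{lemma}
\begin{proof}
Add to the right side of (\ref{flow}) the term $\{\mu_j,\phi\}$, where $\phi=\sum\kappa_i^2\{x_i,\mu_i\}$. If $\mu$ solves the modified equation and $\psi_t$ is the flow of $X_\phi$, then $\mu\circ\psi_t$ solves (\ref{flow}), because $\psi_t$ preserves $\pi$. For $u=\mu-x$, the modified equation is $\partial_tu=\mathcal{F}(u)$, where
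\[\mathcal{F}(u)_j=\sum_i\kappa_i^2\big(\{\mu_i,\{\mu_i,\mu_j\}\}+\{\mu_j,\{x_i,\mu_i\}\}\big)+\ldots\]
and the dots stand for a linear combination of the $\mu_a$ and the $\{\mu_a,\mu_b\}$.

In this proof we use the metric induced by $x$, its Laplacian $\Delta\geq0$, and its $L^2$-product. For even $s\geq4$, put $J=(1+\Delta)^{s/2}$ and $\|u\|_s=\|Ju\|$. We claim that there is an $\eta>0$, independent of $s$, such that
\begin{equation}\label{energy}
\langle J\mathcal{F}(u),Ju\rangle\leq C_s(1+\|u\|_s^2)\qquad\text{if }\|u\|_{C^3}\leq\eta,\ \ t\in[t_0,t_0+1].
\end{equation}

Put $v=Ju$, $Y_a=X_{x_a}$, $N^2=\sum\|Y_av_j\|^2$ and $E=1+\|v\|$. We assume $\|u\|_{C^3}\leq1$, and let the constants in $O(\cdot)$ depend on $s$, $x$ and $\pi$. We need two facts about brackets. First, by (\ref{frame}),
\begin{equation}\label{br1}
|\{f_1,f_2\}|^2\leq|df_1|^2\sum_a|Y_af_2|^2.
\end{equation}
Second,
\begin{equation}\label{br2}
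\|J\{f_1,f_2\}-\{Jf_1,f_2\}-\{f_1,Jf_2\}\|=O\big(\|f_1\|_{C^2}\|f_2\|_s+\|f_1\|_s\|f_2\|_{C^2}\big).
\end{equation}
Indeed, the terms of order $s+1$ in $f_1$ or in $f_2$ cancel. What remains are products $\partial^\alpha f_1\,\partial^\beta f_2$ with $|\alpha|,|\beta|\leq s$ and $|\alpha|+|\beta|\leq s+2$. If one of the orders is at most $2$, the bound is clear. Otherwise, apply to the second derivatives of $f_1$ and $f_2$ Moser's inequality \cite[Chapter 13, \S3]{Tay}:
\[\|\partial^\alpha F_1\,\partial^\beta F_2\|\leq C\big(\|F_1\|_\infty\|F_2\|_{H^m}+\|F_1\|_{H^m}\|F_2\|_\infty\big),\qquad|\alpha|+|\beta|\leq m.\]

Let $f_1,f_2,f_3$ be components of $x$ or of $\mu$, and put $\widehat{x}_a=0$, $\widehat{\mu}_a=v_a$. By (\ref{br1}) and (\ref{br2}), in $L^2$ we have
\[J\{f_2,f_3\}=\{\widehat f_2,f_3\}+\{f_2,\widehat f_3\}+O(E)=O(N+E),\]
and therefore
\[J\{f_1,\{f_2,f_3\}\}=\{f_1,J\{f_2,f_3\}\}+O(N+E).\]
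Integration by parts along $X_{f_1}$, whose divergence is bounded, gives
\[\langle J\{f_1,\{f_2,f_3\}\},v_j\rangle=-\langle\{\widehat f_2,f_3\}+\{f_2,\widehat f_3\},\{f_1,v_j\}\rangle+O((N+E)E).\]
By (\ref{br1}), replacing $\mu$ by $x$ in the brackets on the right costs at most a constant times $\|du\|_\infty N^2$, and this constant is independent of $s$. Summing up,
\begin{align*}
\langle J\mathcal{F}(u),v\rangle\leq{}&\sum_{i,j}\kappa_i^2\big(-\|Y_iv_j\|^2+\langle Y_jv_i,Y_iv_j\rangle-\langle Y_iv_i,Y_jv_j\rangle\big)\\
&+C_0\|du\|_\infty N^2+O((N+E)E),
\end{align*}
with $C_0$ independent of $s$. Integrating by parts again,
\[\langle Y_jv_i,Y_iv_j\rangle-\langle Y_iv_i,Y_jv_j\rangle=\langle v_i,[Y_i,Y_j]v_j\rangle+O(NE)=O(NE),\]
where we used (\ref{br1}) and that $[Y_i,Y_j]$ is Hamiltonian. Since $\kappa_i\geq\kappa(t_0+1)$, the negative term absorbs all occurrences of $N$ if $\eta$ is small. This proves (\ref{energy}). We take $\eta$ so small that $x+u$ is also an immersion.

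Let $\Pi_\nu$ be the projection onto the span of the first $\nu$ eigenfunctions of $\Delta$. Solve the ordinary differential equation $\partial_tu_\nu=\Pi_\nu\mathcal{F}(u_\nu)$, $u_\nu(t_0)=0$. Since $\Pi_\nu$ commutes with $J$, (\ref{energy}) yields $\|u_\nu\|_s^2\leq e^{2C_s(t-t_0)}-1$ as long as $\|u_\nu\|_{C^3}\leq\eta$. Using one $s$ with $H^s\subset C^3$, we see that this condition persists on an interval $[t_0,t_1]$ independent of $\nu$. On this interval, $u_\nu$ and $\partial_tu_\nu$ are bounded in every $H^s$. By the theorems of Rellich and Arzel\`a-Ascoli, a subsequence converges to a smooth solution.
\end{proof}

\subsection{The evolution of the curvature}
Let $\mu$ be a solution of (\ref{flow}) on $[0,T)$ consisting of immersions, and write $\dot\mu=\partial_t\mu$. By Lemma \ref{Weitz}, $\partial_tR=-(DD^\dagger+D^\dagger D)R$, that is,
\[\partial_tR_{ab}=\Big(\sum_i(Z_i+\tfrac12L_i)^2R-\CC R\Big)_{ab}+2\sum_j\kappa_j^2\{R_{aj},R_{jb}\}.\]
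The linear part does not damp $R''$. For this reason we work with
\[U:=\kappa^{-1}R'+\kappa R''.\]
Let $\widetilde\CC$ be the operator on $\Lambda^2\g^*$ equal to $\gamma$ on $\Lambda^2\z^*$ and to $\CC-\gamma$ on its orthogonal complement. Then $\widetilde\CC\geq\gamma$.

For $j\geq 0$, the iterated derivative $\delta^jU$ takes values in $(\g^*)^{\otimes j}\otimes\Lambda^2\g^*$. On functions with values in this space, let $\nabla_i$ be the sum of $Z_i$, of $L_i$ acting on each of the $j$ factors $\g^*$, and of $\frac12L_i$ acting on $\Lambda^2\g^*$. So $\nabla_i-Z_i$ is a constant skew matrix commuting with $\widetilde\CC$. We denote by $\nabla^lu$ the collection of all $\nabla_{i_1}\cdots\nabla_{i_l}u$, and define
\[H:=\partial_t-\sum_i\nabla_i^2+\widetilde\CC,\qquad\HH:=\partial_t-\sum_iZ_i^2.\]
Skewness implies the Bochner inequality
\begin{equation}\label{Boch}
\HH|u|^2\leq-2\gamma|u|^2-2|\nabla u|^2+2|u||Hu|.
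\end{equation}

Below, a \textbf{combination} is a linear combination whose coefficients are polynomials in $\kappa$, depending only on $\g$ and the indices involved. These coefficients are bounded. Checking the cases of central and non-central indices, we find:
\begin{enumerate}[(i)]
\item $\kappa R_{ab}$ and $\kappa_aR_{ab}$ are of the form $\kappa^mU_{ab}$ with $m\geq0$, while $\kappa_a^2R_{ab}$ and $\kappa_a\kappa_bR_{ab}$ are of this form with $m\geq1$. Also, $\kappa X_a$ equals $Z_a$ or $\kappa Z_a$.
\item $\dot\mu_j$ is a combination of components of $U$ and $\nabla U$, and $\kappa_j\dot\mu_j$ is $\kappa$ times such a combination.
\item $(HU)_{ab}$ is a combination of the functions $\kappa\{U_{aj},U_{jb}\}$.
\end{enumerate}
Item (ii) follows from (i) and (\ref{flow}). For (iii), if $a$ and $b$ are central, then $(HU)_{ab}=2\kappa\sum_j\{\kappa_jR_{aj},\kappa_jR_{jb}\}$. If $a$ is not central, then $(HU)_{ab}=2\sum_j\{U_{aj},\kappa_j^2R_{jb}\}$.

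To keep track of higher derivatives, put
\[p_j:=\delta^{j+1}\mu,\qquad w_j:=\delta^{j+1}U\qquad(j\geq0).\]
We call \textbf{letters} the components of $p_j$ and of $\nabla^lw_j$. The former have weight $j$, degree $0$ and order $0$. The latter have weight $j$, degree $1$ and order $l$. These three numbers are added over products. Let $\OO(k,e,q)$ be the set of combinations of products of letters of total weight at most $k$, degree at least $e$, and order at most $q$. The essential point of the next lemma is that the nonlinear terms do not raise the weight.

\begin{lemma}\label{evol}
For $k\geq0$ and $l\geq1$, we have componentwise
\begin{gather*}
\delta^{k+1}\dot\mu,\ \partial_tp_k\in\OO(k,1,1),\qquad Hw_k\in\OO(k,2,1),\\
H\nabla^lw_k\in\big(\text{combination of }w_k,\nabla w_k,\ldots,\nabla^{l+1}w_k\big)+\OO(k,2,l+1).
\end{gather*}
\end{lemma}
\begin{proof}
Apply Lemma \ref{comm}(a) to $Y=Z_i$, with $s_{ab}=c_{iab}$ and $v_a=\kappa_iR_{ia}$. The term with $s_{ab}$ cancels against the action of $L_i$ on the new index. By (i), we obtain
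\begin{equation}\label{c1}
\nabla_i\delta u=\delta\nabla_iu+A_i\delta u,\qquad A_i\in\OO(0,1,0),
\end{equation}
where $A_i$ is a matrix acting on the new index. It follows that
\begin{equation}\label{r1}
\delta_a\OO(k,e,q)\subset\OO(k+1,e,q)\qquad\text{for }q\leq1.
\end{equation}
Starting from $Z_i\mu_a=\sum c_{iab}\mu_b+\kappa_iR_{ia}$, the same commutator gives $Z_ip_j\in\OO(j,0,0)$ by induction on $j$. Hence, for all $q$,
\begin{equation}\label{r2}
Z_i\OO(k,e,q)\subset\OO(k,e,q+1).
\end{equation}
By (ii) and (\ref{c1}), $\delta\dot\mu\in\OO(0,1,1)$. So Lemma \ref{comm}(a) with $Y=\partial_t$ gives
\begin{equation}\label{c2}
\partial_t\delta u=\delta\partial_tu+A_0\delta u,\qquad A_0\in\OO(0,1,1).
\end{equation}
The claims about $\delta^{k+1}\dot\mu$ and $\partial_tp_k$ now follow from (\ref{r1}) by induction.

By (iii), (i) and Lemma \ref{comm}(b), we have $\delta HU\in\OO(0,2,1)$. For $u=\delta^kU$, equations (\ref{c1}) and (\ref{c2}) give
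\[H\delta u-\delta Hu=A_0\delta u-\sum_i\big(A_i\delta\nabla_iu+\nabla_i(A_i\delta u)\big)\in\OO(k,2,1).\]
With (\ref{r1}), induction on $k$ shows that $Hw_k\in\OO(k,2,1)$.

Finally, by (\ref{frame}),
\begin{align*}
[Z_i,Z_j]&=\sum_ac_{ija}Z_a+\sum_a\delta_a(\kappa_i\kappa_jR_{ij})X_a,\\
[\partial_t,Z_j]&=(\dot\kappa_j/\kappa_j)Z_j+\sum_a\delta_a(\kappa_j\dot\mu_j)X_a.
\end{align*}
By (i) and (ii), the last sums in these two lines are of the form $\sum\OO(0,1,0)Z_a$ and $\sum\OO(0,1,1)Z_a$, respectively. The last claim follows by induction on $l$ from (\ref{r2}) and
\[H\nabla_j-\nabla_jH=[\partial_t,\nabla_j]-\sum_i\big(\nabla_i[\nabla_i,\nabla_j]+[\nabla_i,\nabla_j]\nabla_i\big).\qedhere\]
\end{proof}

\subsection{Decay estimates}
We use the maximum principle in the following form. If $\Phi$ is smooth on $M\times[0,T)$, then $\max_M\Phi$ is locally Lipschitz in $t$. For almost all $t$, its derivative equals $\partial_t\Phi$ at any maximum point. At such a point $Z_i^2\Phi\leq0$, and so $\partial_t\Phi\leq\HH\Phi$. No ellipticity is needed for this. Put $\tau=t/(1+t)$.

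\begin{lemma}\label{first}
There are $\varepsilon,C>0$, depending only on $\g$, such that if $\rho_0:=\max|w_0(0)|\leq\varepsilon$, then
\[|w_0|+\tau^{1/2}|\nabla w_0|\leq C\rho_0e^{-\gamma t/4},\qquad|U|\leq e^{-\gamma t/2}\max|U(0)|.\]
\end{lemma}
\begin{proof}
Write $w=w_0$. Where $|w|\leq1$, Lemma \ref{evol} and the boundedness of $p_0$ give
\[|Hw|\leq C|w|(|w|+|\nabla w|),\qquad|H\nabla w|\leq C(|w|+|\nabla w|+|\nabla^2w|+|\nabla w|^2).\]
By (\ref{Boch}), there are $\varepsilon_1\leq1$ and $C_1$ such that, where $|w|\leq\varepsilon_1$,
\[\HH|w|^2\leq-\gamma|w|^2-|\nabla w|^2,\qquad\HH|\nabla w|^2\leq C_1(|w|^2+|\nabla w|^2+|\nabla w|^3).\]
Let $\Phi=\tau|\nabla w|^2+B|w|^2$, with $B\geq1$. Where $\Phi\leq\varepsilon_1^2$, we have $|w|\leq\varepsilon_1$ and $\tau|\nabla w|\leq1$. Hence
\[\HH\Phi\leq(1+2C_1-B)|\nabla w|^2+(C_1-B\gamma)|w|^2\leq-\tfrac\gamma2\Phi,\]
for $B$ large depending only on $\g$. If $B\varepsilon^2<\varepsilon_1^2$, the maximum principle shows that $\Phi$ never reaches $\varepsilon_1^2$, and that $\Phi\leq B\rho_0^2e^{-\gamma t/2}$.

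By (iii), (i) and (\ref{frame}), $|HU|\leq C|w|(|U|+|\nabla U|)$. After decreasing $\varepsilon$, (\ref{Boch}) gives $\HH|U|^2\leq-\gamma|U|^2$, which proves the second estimate.
\end{proof}

This fixes the constant $\varepsilon$ of Theorem \ref{T3}. The higher derivatives require no further smallness.

\begin{lemma}\label{higher}
Assume $\rho_0\leq\varepsilon$. Let $k,m\geq0$ and $0<\rho\leq K_0$. Suppose that at $t=0$ we have $|w_j|\leq\rho$ and $|p_j|\leq K_0$ for all $j\leq k$. Then there are $K,\theta>0$, depending only on $\g,k,m,K_0$, such that on $[0,T)$
\[|p_k|\leq K,\qquad\tau^{l/2}|\nabla^lw_k|\leq K\rho\,e^{-\theta t}\quad(0\leq l\leq m).\]
\end{lemma}
\begin{proof}
We use lexicographic induction on $(k,m)$. Lemma \ref{first} covers $k=0$, $m\leq1$. So we may assume that $k=0$ and $m\geq2$, or that $k\geq1$ and $m\geq1$. In the first case, call the components of $\nabla^mw_0$ and $\nabla^{m+1}w_0$ \textbf{new}. In the second case, call the letters of weight $k$ new. The other letters that occur below are \textbf{old}. They are finite in number, and they satisfy the lemma with a common rate $\theta\leq\gamma$. The constant $K$ may grow from line to line. Put
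\[y_l=\rho^{-1}\tau^{l/2}|\nabla^lw_k|,\qquad b=1+|p_k|,\qquad\sigma=\tau^{-1/2}e^{-\theta t}.\]

For $l\leq m$, a product in $\OO(k,2,l+1)$ contains at most one new factor. If $k\geq1$, this is because its weight is at most $k$. If $k=0$, it is because its order is at most $m+1<2m$. So the product has at least one old factor of degree $1$, and it is bounded by
\[K\rho\,\tau^{-l/2}\sigma\,(b+y_0+\cdots+y_{l+1}).\]
Lemma \ref{evol} and (\ref{Boch}) now give, for $t>0$ and $1\leq l\leq m$,
\begin{align*}
\HH y_0^2&\leq-2\gamma y_0^2-2\tau^{-1}y_1^2+K\sigma y_0(b+y_0+y_1),\\
\HH y_l^2&\leq l\tau^{-1}y_l^2-2\tau^{-1}y_{l+1}^2+K\tau^{-1/2}y_l(y_0+\cdots+y_{l+1})+K\sigma y_lb.
\end{align*}
By Young's inequality and $\tau\leq1$, these imply
\begin{align*}
\HH y_0^2&\leq-2\gamma y_0^2-\tau^{-1}y_1^2+K\sigma y_0(b+y_0),\\
\HH y_l^2&\leq-\tau^{-1}y_{l+1}^2+Ky_0^2+K\tau^{-1}(y_1^2+\cdots+y_l^2)+K\sigma y_lb.
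\end{align*}
Let $F=\sum_{l=0}^mB^{-l}y_l^2$, with $B\geq\max(2,\,2K/\gamma,\,2K+\gamma)$. In the sum of the inequalities, the negative terms dominate, and
\[\HH F\leq-\gamma F+K\sigma(F+b\sqrt F).\]
Similarly, $\partial_tp_k\in\OO(k,1,1)$ gives
\[|\partial_tp_k|\leq K\tau^{-1/2}\sqrt F+K\sigma b.\]
By the maximum principle, $E(t):=1+\max|p_k|^2+e^{\theta t}\max F$ satisfies, almost everywhere,
\[E'\leq K\tau^{-1/2}e^{-\theta t/2}E.\]
The coefficient is integrable on $(0,\infty)$, and $E(0)\leq2+K_0^2$. So $E$ is bounded, which proves the lemma with rate $\theta/2$.
\end{proof}

\subsection{Convergence}

\begin{proof}[Proof of Theorem \ref{T3}]
We may assume $R\neq0$. By Lemma \ref{short} and Zorn's lemma, there is a solution $\mu(t)$ of (\ref{flow}) on an interval $[0,T)$ which starts at the given map, consists of immersions, and cannot be extended. At $t=0$ we have $U=R$, so $\rho_0=\max|dR|\leq\varepsilon$.

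Fix $k\geq1$. The initial values of $p_0,\ldots,p_{k-1}$ depend only on $\mu(0)$. Those of $w_0,\ldots,w_{k-1}$ are bounded by $\rho:=C\|R\|_{C^k}$, where $R$ is the initial curvature and $C$ depends only on $\mu(0)$ and $k$. We let $K$ and $\theta$ denote constants with the dependence allowed in the theorem. Lemmas \ref{evol} and \ref{higher} give
\begin{equation}\label{speed}
|\delta^j\dot\mu|\leq K\rho\,\tau^{-1/2}e^{-\theta t}\qquad(1\leq j\leq k),
\end{equation}
and the right side is integrable on $(0,\infty)$.

We convert this into estimates in fixed norms. By (ii) and (\ref{frame}),
\[|\dot\mu|\leq C\big(|U|+|w_0|(|\mu|+|U|)\big).\]
So Lemma \ref{first} and Gronwall's inequality show that $\mu$ is bounded, and that (\ref{speed}) also holds for $j=0$. For $Y\in TM$ we have $|\partial_td\mu(Y)|\leq|\delta\dot\mu|\,|d\mu(Y)|$. Hence the metrics induced by the $\mu(t)$ are uniformly equivalent. For time-independent vector fields $Y_1,\ldots,Y_j$, iteration of (\ref{frame}) gives
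\[\partial_t(Y_1\cdots Y_j\mu)=\sum_a(Y_1\cdots Y_j\mu_a)\,\delta_a\dot\mu+\ldots,\]
where the dots are linear in $\delta^2\dot\mu,\ldots,\delta^j\dot\mu$, with coefficients polynomial in the derivatives of $\mu$ of order less than $j$. By induction on $j$ and Gronwall's inequality, $\mu$ is bounded in $C^k$, and
\begin{equation}\label{final}
\|\dot\mu\|_{C^k}\leq K\rho\,\tau^{-1/2}e^{-\theta t}.
\end{equation}

This holds for every $k$. So, as $t\to T$, the maps $\mu(t)$ converge in $C^\infty$ to a map $\widetilde\mu$, which is an immersion because the metrics are uniformly equivalent. If $T$ were finite, Lemma \ref{short} would continue the solution beyond $T$. The continuation would be smooth at $T$, since (\ref{flow}) determines all time derivatives. Hence $T=\infty$.

By Lemma \ref{first}, $R'=\kappa U'$ tends to $0$. So the curvature of $\widetilde\mu$ takes values in $\Lambda^2\z^*$, which is the required bracket relation. Integration of (\ref{final}) gives the estimate.
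\end{proof}

\section{Proof of Theorem \ref{T2}}

Write points of $\g^*$ as $(\xi_\kk,z)\in\kk^*\oplus\z^*$. Fix a smooth function $\chi:[0,\infty)\to[0,1]$ which is $0$ on $[0,1]$ and $1$ on $[2,\infty)$. We use the following elementary fact. Suppose that a family of tensors is bounded in $C^p$, tends to $0$ in $C^{p-1}$, and has supports whose volume tends to $0$. Then it tends to $0$ in $C^{p-1,\alpha}$ and in $W^{p,q}$.

\begin{proof}[Proof of part (a)]
The $C^1$-topology is admissible by Theorem \ref{T1}.

If $\dim\z=1$, consider the Poisson structures $\pi_r=\chi(|\xi_\kk|/r)\pS$. Since $\pS=O(|\xi_\kk|)$, the difference $\pi_r-\pS$ is $O(r)$, is bounded in $C^1$, and is supported near the two poles. Each $\pi_r$ vanishes on an open set, whereas $f\pS$ vanishes only at the poles. So they are not isomorphic.

Now let $\g$ be semisimple and different from $\mathfrak{su}(2)$, so of rank at least two. Let $T\subset G$ be a maximal torus, and let $\Sigma$ be the intersection of $\Sp$ with an open Weyl chamber in $\mathfrak{t}^*$. We recall the following standard facts from \cite[sections 2 and 3]{Ma1}. The union of the leaves of maximal dimension is an open set diffeomorphic to $G/T\times\Sigma$. Its leaves are $(G/T\times\{\xi\},\omega_\xi)$, where $\omega_\xi$ depends linearly on $\xi\in\mathfrak{t}^*$. The map $\xi\mapsto[\omega_\xi]$ is an isomorphism $\mathfrak{t}^*\cong H^2(G/T;\mathbb{R})$.

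Since $\dim\Sigma\geq1$, for small $r$ we can define $\vartheta_r:\Sigma\to\Sigma$ by $\vartheta_r(y)=\chi(|y|/r)y$ in a fixed coordinate ball, and as the identity elsewhere. Let $\pi_r$ be the Poisson structure obtained from $\pS$ by replacing $\omega_\xi$ with $\omega_{\vartheta_r(\xi)}$. Again, $\pi_r-\pS$ is $O(r)$, is bounded in $C^1$, and has support of small volume.

The map $\vartheta_r$ is constant on a ball. So $\pi_r$ has uncountably many mutually symplectomorphic leaves of maximal dimension. The maximal leaves of $f\pS$ carry the forms $\omega_{\xi/f(\xi)}$, whose classes are pairwise distinct. Diffeomorphisms of $G/T$ preserve the integral lattice, so they act on $H^2(G/T;\mathbb{R})$ through a countable group. Hence each maximal leaf of $f\pS$ is symplectomorphic to at most countably many others, and $\pi_r$ is not isomorphic to $f\pS$.
\end{proof}

\begin{proof}[Proof of part (b)]
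Let $\pi$ be $C^2$-close to $\pS$. By Theorem \ref{T1}, $\pi$ is isomorphic to $g\pS+\beta$, with $g$ $C^2$-close to $1$. So $S_g$ has definite second fundamental form, and it contains no line segment. The bivector $\varphi_{g*}\beta$ is tangent to $S_g$ and takes values in $\Lambda^2\z^*$. On the open set where it is nonzero, the plane $\z^*$ is therefore tangent to $S_g$. If this set were nonempty, the integral curves of a constant vector field in $\z^*$ would be segments in $S_g$. Thus $\beta=0$.

For the negative statement, consider the Casimirs
\[f_r=\big(1-(1-\chi(|z|/r))|z|^2\big)^{1/2}.\]
The function $f_r-1$ is $O(r)$ in $C^1$, is bounded in $C^2$, and is supported in $|z|\leq2r$. For $|z|\leq r$ we have $f_r=|\xi_\kk|$. So $S_{f_r}$ contains the cylinder $\{|\xi_\kk|=1\}\times\{|z|<r\}$ as an open subset. There, $\pi_\g$ is the product of the Lie-Poisson sphere of $\kk$ with the zero structure.

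Add to it $u(z)\,\partial_{z_1}\wedge\partial_{z_2}$, where $u\neq0$ is supported in $|z|<r$. The result is a product of Poisson structures on the cylinder, so it is Poisson on $S_{f_r}$. Its maximal rank exceeds that of $\pi_\g$ by two, so it is not isomorphic to any $f\pS$. Pull it back by $\varphi_{f_r}$, and choose $u$ so small that the pullback is within $r$ of $f_r\pS$ in $C^2$. These structures tend to $\pS$ in $C^{1,\alpha}$ and in $W^{2,q}$.
\end{proof}

\begin{proof}[Proof of part (c)]
For $s\neq0$, the bivector
\[\pi_\g+s\,(z_1\partial_{z_2}\wedge\partial_{z_3}+z_2\partial_{z_3}\wedge\partial_{z_1}+z_3\partial_{z_1}\wedge\partial_{z_2})\]
is a linear Poisson structure tangent to $\Sp$. Its maximal rank on $\Sp$ exceeds that of every $f\pS$ by two. As $s\to0$, its restriction tends to $\pS$ in $C^\infty$.
\end{proof}

\section{The case of $\mathfrak{su}(3)$}

For $\g=\mathfrak{su}(3)$, the sphere $\Sp$ has dimension seven. By \cite[section 5]{Ma1}, composition with the normalized cubic invariant $\Sp\to[-1,1]$ identifies $C^\infty([-1,1])$ with $\mathfrak{Casim}(\Sp)$, and the outer automorphism acts by $F(x)\mapsto F(-x)$. By the open mapping theorem, this identification is an isomorphism of Fr\'echet spaces. So Theorem \ref{T1} shows that, in the $C^\infty$-topology, an open neighborhood of $\pS$ in the Poisson moduli space is homeomorphic to
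\[C^\infty([-1,1])/\mathbb{Z}_2.\]

This family contains every Poisson structure in a $C^1$-ball around $\pS$. In particular, such a structure has exactly two leaves diffeomorphic to $\mathbb{C}P^2$, and all its other leaves are flag manifolds. By Theorem \ref{T2}, the family contains no $C^{0,\alpha}$-ball of Poisson structures around $\pS$ with $\alpha<1$.

\end{document}
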